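\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exa}[thm]{Example}

\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\dist}{\operatorname{dist}}

\title{Normal forms of $p$-divisible groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent
{\bf ABSTRACT.} We give normal forms for all $p$-divisible groups over an algebraically closed field of characteristic $p$. The groups of dimension $d$ and codimension $c$ fall into $\binom{c+d}{d}$ disjoint families indexed by lattice paths. Each family is given by an explicit matrix with free parameters, it contains each of its members finitely many times, and its Newton polygon is the concave hull of the path. The same holds for polarized groups and, more generally, for every unramified reductive group and minuscule cocharacter. It follows that every minuscule affine Deligne--Lusztig variety is the bijective image of a disjoint union of iterated affine bundles over classical Deligne--Lusztig varieties. The proof uses a partition that depends on a real number $t\in(0,1)$. It is the Ekedahl--Oort stratification for small $t$ and it refines the Newton stratification for $t$ close to $1$.

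\section{Introduction}

Fix a prime $p$ and an algebraically closed field $k$ of characteristic $p$. Write $O$ for the Witt ring of $k$, $L$ for $O[\frac1p]$, $\sigma$ for the Frobenius of $L$, and $[s]\in O$ for the Teichm\"uller lift of $s\in k$. Consider $p$-divisible groups $H$ over $k$ of dimension $d$ and codimension $c$. There are finitely many possibilities for the isogeny class of $H$ (see [Ma]) and for $H[p]$ (see [Kra] and [Oo2]), but $H$ itself depends on continuous parameters. It is determined by a truncation $H[p^m]$ (see [Tr]). Nicole and Vasiu showed that $m=d$ suffices in the supersingular case, as a step towards the classification of supersingular $p$-divisible groups with or without a principal quasi-polarization (see [NV]). The optimal level in general was found in [LNV]. These results say how much of $H$ one has to know. Our aim is to list the groups $H$.

Let $\la=(\la_1,\ldots,\la_{c+d})$ be a word with $c$ zeros and $d$ ones. Let $\nu_1\ge\cdots\ge\nu_{c+d}$ be the slopes of the least concave polygon on or above the points $(i,\la_1+\cdots+\la_i)$, $0\le i\le c+d$. Put
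\begin{align*}
I_\la&:=\{(i,j)\mid i<j,\ \nu_i=\nu_j,\ \la_i=1,\ \la_j=0\},\\
I'_\la&:=\{(i,j)\mid i<j,\ \nu_i>\nu_j,\ \la_i=0,\ \la_j=1\}.
\end{align*}
For $0<t<1$, exactly one non-increasing vector $\xi\in\R^{c+d}$ is a rearrangement of $t\xi+\la$. The shortest permutation $w$ with $\xi_{w(i)}=t\xi_i+\la_i$ for all $i$ is the same for all $t$ close to $1$ (see Lemma \ref{xi}). Let $\dot w_\la$ be its matrix $e_i\mapsto e_{w(i)}$. With $E_{ji}$ the elementary matrices and $s\in k^{I_\la\cup I'_\la}$, put
$$\phi_\la(s):=\Big(1+\sum_{I_\la}[s_{ij}]E_{ji}\Big)\,\dot w_\la\,\sigma\,\Big(1+\sum_{I'_\la}[s_{ij}]E_{ji}\Big)\operatorname{diag}(p^{\la_1},\ldots,p^{\la_{c+d}}).$$

\begin{thm}\label{GL}
The contravariant Dieudonn\'e module of $H$ is isomorphic to $(O^{c+d},\phi_\la(s))$ for exactly one word $\la$ and for a finite, non-empty set of parameters $s$. For every $s$, the Newton slopes of $\phi_\la(s)$ are $\nu_1,\ldots,\nu_{c+d}$.
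\end{thm}

Thus the supersingular groups of height $2d$ form $\frac1{d+1}\binom{2d}{d}$ families, one for each Dyck word. Equivalently, they are listed, with finite repetitions, by the Young diagrams inside the staircase $(d-1,\ldots,1)$ whose boxes are filled with elements of $k$.

We prove Theorem \ref{GL} with arbitrary additional structure. Let $G$ be a reductive group scheme over $\Z_p$, with a maximal torus $T$ contained in a Borel subgroup. Let $\Phi$ and $W$ be the absolute root system and Weyl group, and let $2\rho$ be the sum of the positive roots. We endow $V:=X_*(T)\otimes\R$ with an inner product invariant under $W$ and $\sigma$. Let $C\subseteq V$ be the closed dominant chamber. Let $\mu\in C$ be a minuscule cocharacter i.e., $\alpha(\mu)\in\{-1,0,1\}$ for all $\alpha\in\Phi$. Let $G'$ be either $G$ or its derived group, and put
$$K:=G'(O),\qquad \cD:=K\sigma p^\mu K\subseteq G(L)\rtimes\langle\sigma\rangle .$$
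The objects to be classified are the $K$-conjugacy classes in $\cD$. For $G'=G=\mathbf{GL}_{c+d}$ and $\mu=(1^d,0^c)$ they are the groups $H$ above. For $G=\mathbf{GSp}_{2d}$, $G'=\mathbf{Sp}_{2d}$, and $\mu=(1^d,0^d)$ they are the principally quasi-polarized $p$-divisible groups of height $2d$.

For $\la\in W\mu$, let $\nu=\nu(\la)$ be the point of $C$ nearest to the average $\la^\diamond$ of the $\sigma$-orbit of $\la$. Put
$$I_\la:=\{\alpha>0\mid\alpha(\nu)=0,\ \alpha(\la)=1\},\qquad I'_\la:=\{\alpha>0\mid\alpha(\nu)>0,\ \alpha(\la)=-1\},$$
and $\delta(\la):=|I_\la|+|I'_\la|$. We will see that $\delta(\la)=\rho(\mu+\la-2\nu)$. For $t$ close to $1$, let $w_\la\in W$ be the shortest element for which the equation $\xi=w_\la\sigma(t\xi+\la)$ has a solution $\xi\in C$. Let $\dot w_\la\in K$ represent it. For $\alpha\in\Phi$, let $x_\alpha:\mathbb G_a\to G_O$ parametrize the root group of $-\alpha$; this sign simplifies the formulas below. For $s\in k^{I_\la\cup I'_\la}$ put
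$$\phi_\la(s):=\prod_{\alpha\in I_\la}x_\alpha([s_\alpha])\cdot\dot w_\la\,\sigma\cdot\prod_{\alpha\in I'_\la}x_\alpha([s_\alpha])\cdot p^\la\in\cD .$$
As $\la$ is minuscule, the factors of each of the two products commute.

\begin{thm}\label{normal}
Each $\phi\in\cD$ is $K$-conjugate to $\phi_\la(s)$ for exactly one $\la\in W\mu$ and for a finite, non-empty set of parameters $s\in k^{\delta(\la)}$. For every $s$, the Newton point of $\phi_\la(s)$ is $\nu(\la)$.
\end{thm}

We call $\la$ the {\it type} of $\phi$. The next theorem describes the objects of a given type inside an isogeny class. Take $G'=G$. For $\phi\in\cD$, let $J$ be its centralizer in $G(L)$ and let
$$X(\phi):=\{gK\in G(L)/K\mid g^{-1}\phi g\in\cD\}$$
be its affine Deligne--Lusztig variety. This is a perfect scheme, and in the two cases mentioned above it comes from a Rapoport--Zink space by perfection (see [Zh]). All varieties below are perfect ones. An {\it affine bundle} is a Zariski locally trivial bundle of affine spaces.

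\begin{thm}\label{geometry}
Let $\nu$ be the Newton point of $\phi\in\cD$. There exists a $J$-equivariant morphism
$$\coprod_{\la\in W\mu,\ \nu(\la)=\nu}J\times^{J_\la}Z_\la\longrightarrow X(\phi)$$
that is bijective on $k$-valued points. Here $J_\la$ is a parahoric subgroup of $J$, and $Z_\la$ is a variety of dimension $\delta(\la)$ obtained from a classical Deligne--Lusztig variety by a finite tower of $J_\la$-equivariant affine bundles. The part indexed by $\la$ maps onto the points $gK$ for which $g^{-1}\phi g$ has type $\la$.
\end{thm}

We do not assert that the maps $Z_\la\to X(\phi)$ are immersions, and we do not determine the closures of their images.

Although the parameter $s$ is not unique, the families can be counted exactly. For a power $q$ of $p$, let $K(q)$ be the group of points of $G'$ over the Witt ring of $\F_q$.

\begin{cor}\label{count}
Suppose that $G$ is split and that $k=\overline\F_p$. Let $\la\in W\mu$.

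\smallskip\noindent
{\bf (a)} Exactly $q^{\delta(\la)}$ of the $K$-conjugacy classes of type $\la$ contain an element defined over the Witt ring of $\F_q$.

\smallskip\noindent
{\bf (b)} For the bi-invariant probability measure on $K(q)\sigma p^\mu K(q)$, the type $\la$ has probability $q^{\rho(\mu+\la)}/\sum_{\la'\in W\mu}q^{\rho(\mu+\la')}$.
\end{cor}

For $G'=\mathbf{Sp}_{2d}$, part (b) gives the distribution of the Newton polygon of a random Dieudonn\'e module of each height, a problem raised in [CEZ].

Here is the closest earlier work. Manin parametrized the groups in an isogeny class by finite quotients of constructible sets, and he made this explicit for isosimple groups and in dimension two (see [Ma, Ch. III]; see also [dJO] for the cells in the isosimple case). Oort's normal form concerns groups of $a$-number one (see [Oo1]). Basic varieties $X(\phi)$ are unions of classical Deligne--Lusztig varieties in the fully Hodge--Newton decomposable cases (see [VW] and [GHN]); for $\mathbf{GSp}_{2d}$ this means $d\le2$. In general, Deligne--Lusztig reduction gives pieces that depend on choices and that involve $\mathbb G_m$-bundles (see [He]). Building on [Ni], Shimada studied the Chen--Viehmann strata with parahoric stabilizer, for basic $\phi$ and irreducible $\Phi$. Their $J$-orbits are as many as the types in Theorem \ref{geometry} and their dimensions have the same form, but they exhaust $X(\phi)$ only in the weakly fully Hodge--Newton decomposable cases (see [Sh]). Affine bundles occur in the passage from $\mathbf{GL}_n$ to a Levi subgroup in [Li]. Dyck paths occur in Kret's computation of the cohomology of certain basic strata (see [Kre]), to which Corollary \ref{count} is closely related in type $A$.

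The new ingredient is the following construction. An element $\phi$ is an isometry of the Bruhat--Tits building, as in [CN]. If we compose it with the homothety of ratio $t<1$ centered at the origin, we get a contraction, and so a canonical fixed point. The position of this point relative to the Hodge filtration is an element of $W\mu$. For $t\le\frac12$ it is the Ekedahl--Oort invariant, and for $t$ close to $1$ it is the type. Fixed points of such contractions are a classical tool in nonlinear analysis (see [Br]). The equation for $\xi$ is a twisted form of the one behind the tilings of Waldspurger and Meinrenken (see [Wa] and [Me]). Our successive approximations are in the style of [NV, Prop. 2.1] and [GHKR].

Section 2 defines the invariants attached to $t$ and determines their behavior at both ends of the interval $(0,1)$. Theorems \ref{GL} and \ref{normal} are proved in Section 3. Theorem \ref{geometry} and Corollary \ref{count} are proved in Section 4.

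\section{Basic invariants of Dieudonn\'e modules with a group}

\subsection{The building.}\label{building}
We use the following standard facts (see [BT, \S\S6.4, 7.1, 7.4, 7.6] and [Ti]). The extended building $\cB$ of $G(L)$ is a complete CAT(0) space on which $G(L)\rtimes\langle\sigma\rangle$ acts by isometries. It contains $V$ as an apartment. On $V$, the groups $W$ and $\langle\sigma\rangle$ act linearly and $p^\la$ acts as the translation by $\la$. The stabilizer in $G(L)$ of the origin $o$ is $G(O)$. Each $K$-orbit in $\cB$ meets $C$ in exactly one point. For $z\in\cB$ and $0<t<1$, let $tz$ be the point of the segment $[o,z]$ at distance $t\dist(o,z)$ from $o$. The CAT(0) inequality gives $\dist(tz,tz')\le t\dist(z,z')$.

An {\it affine root} is a function $a=\alpha+n$ on $V$ with $\alpha\in\Phi$ and $n\in\Z$, or a constant function $n\in\Z_{\ge0}$. In the first case $U_a:=x_\alpha(p^nO)$. In the second case $U_a$ is the $n$-th congruence subgroup of $K\cap T(O)$. The group $U_a$ fixes the points of $V$ where $a\ge0$, and $U_a/U_{a+1}$ is a $k$-vector space if $a\ne0$. For a set $R$ of affine roots, let $U(R)$ be the group generated by the $U_a$ with $a\in R$. The subgroup of $K$ that fixes a bounded set $\Omega\subseteq V$ pointwise is $U(\{a\mid a\ge0\text{ on }\Omega\cup\{o\}\})$.

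Our sets $R$ will consist of functions that are non-negative at a common point. They will be stable under $a\mapsto a+1$ and under those sums that are affine roots. For $a,b\in R$ with $a+b\neq 0$, the commutator of $U_a$ and $U_b$ lies in the group generated by the $U_{ia+jb}$ with $i,j\ge1$. Suppose that all pairs $\pm a$ in $R$ belong to a Levi subgroup $M_1\supseteq T$. Then each element of $U(R)$ is uniquely a product, in a fixed order, of one factor in $M_1(L)$ and one factor in each root group outside $M_1$, and these factors lie in the subgroups prescribed by $R$. Consequently, intersections of such groups with each other, or with a parabolic subgroup that contains $M_1$, are computed root by root.

\subsection{The point $\xi_t$.}
Let $e$ be the exponent of the finite group of automorphisms of $V$ generated by $W$ and $\sigma$. We call $t\in(0,1)$ {\it regular} if it is not a root of a non-zero polynomial of degree less than $e$ with coefficients in $\{-1,0,1\}$. All but finitely many $t$ are regular, and so are all $t\le\frac12$.

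\begin{lem}\label{xi}
Let $\la\in W\mu$ and $t\in(0,1)$.

\smallskip\noindent
{\bf (a)} There exists a unique $\xi_t=\xi_t(\la)\in C$ such that for some $w\in W$ we have
\begin{equation}\label{eqxi}
\xi_t=w\sigma(t\xi_t+\la).
\end{equation}

\noindent
{\bf (b)} Let $t$ be regular. The set $\Phi_0$ of roots that vanish at $\xi_t$ is stable under $w\sigma$, and its elements vanish at $\la$. Neither $\Phi_0$ nor the set of solutions $w$ of \eqref{eqxi} changes when $t$ moves in an open interval of regular values. An affine root that vanishes at $\xi_t$ throughout such an interval lies in $\Phi_0\cup\{0\}$.
\end{lem}

\begin{proof}
The map that takes $v\in V$ to its dominant conjugate $v^+$ does not increase distances. So $\xi\mapsto(\sigma(t\xi+\la))^+$ is a contraction of $C$, and (a) follows.

Put $\theta:=w\sigma$. Equation \eqref{eqxi} is equivalent to
\begin{equation}\label{series}
\xi_t=\frac1{1-t^e}\sum_{i=0}^{e-1}t^i\theta^{i+1}\la .
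\end{equation}
Each $\theta^i\la$ is minuscule. Thus for regular $t$, a root vanishes on the right hand side if and only if it vanishes at all $\theta^i\la$. This gives the first assertion of (b). It also shows that no root changes sign on the right hand side when $t$ moves through regular values. So this vector stays dominant, and by (a) it stays equal to $\xi_t$. The solutions $w$ form a coset of the Weyl group of $\Phi_0$, so they do not change. Finally, for $\alpha\in\Phi$ the rational function $\alpha(\xi_t)$ given by \eqref{series} vanishes at $t=\infty$. Hence it is not a non-zero constant.
\end{proof}

\subsection{The partition attached to $t$.}
Let $t$ be regular and let $\la\in W\mu$. Let $w$ be the shortest solution of \eqref{eqxi}, and put $\theta:=w\sigma$ and $f=f_\la:=\dot w\sigma p^\la\in\cD$. For $v\in V$ we have $f(v)=\theta(v+\la)$. In particular,
$$f(-\la)=o\qquad\text{and}\qquad f(t\xi_t)=\xi_t .$$
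We write ${}^fg:=fgf^{-1}$ and $fa:=a\circ f^{-1}$, so that ${}^fU_a=U_{fa}$. Let $Q_t=Q_t(\la)$ be the stabilizer of $\xi_t$ in $K$, and let $A_t$ be the stabilizer of $-\la$ in $Q_t$. As $\cD f^{-1}\subseteq G'(L)$, we have
\begin{equation}\label{coset}
Q_tf=\{\phi\in\cD\mid\phi(-\la)=o,\ \phi(t\xi_t)=\xi_t\}.
\end{equation}
This set is stable under conjugation by $A_t$. Let $S_t(\la)$ be the union of its $K$-conjugates.

Let $K_m$ be the kernel of $K\to G(O/p^m)$. For $G'=G$, the {\it Ekedahl--Oort classes} in $\cD$ are the sets $\bigcup_{g\in K}gK_1\phi K_1g^{-1}$. There are $|W\mu|$ of them (see [Vi, Thm. 1.1]).

\begin{thm}\label{partition}
Let $t$ be regular.

\smallskip\noindent
{\bf (a)} The set $\cD$ is the disjoint union of the $S_t(\la)$ with $\la\in W\mu$. If $g\in K$ conjugates some element of $Q_tf$ into $Q_tf$, then $g\in A_t$.

\smallskip\noindent
{\bf (b)} The sets $S_t(\la)$ do not change when $t$ moves in an interval of regular values.

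\smallskip\noindent
{\bf (c)} If $t\le\frac m{m+1}$, then $K_mS_t(\la)K_m=S_t(\la)$. If $t\le\frac12$ and $G'=G$, then the $S_t(\la)$ are the Ekedahl--Oort classes.
\end{thm}

\begin{proof}
For each isometry $\phi$ of $\cB$, the map $z\mapsto\phi(tz)$ is a contraction. Let $u_t(\phi)$ be its unique fixed point. For $g\in K$ we have $u_t(g\phi g^{-1})=g\,u_t(\phi)$.

Let $\phi\in\cD$. After a conjugation we can assume that $\xi:=u_t(\phi)$ lies in $C$. The point $\phi^{-1}(o)$ lies in the $K$-orbit of $-\mu$. As $\mu$ is minuscule, this orbit is a flag variety of $G'_k$, and its $T$-fixed points are the $-\la$ with $\la\in W\mu$. Let $K_C$ be the group generated by $U_0$ and by the $x_\alpha(O)$ with $\alpha>0$. It fixes $C$ pointwise and it surjects onto a Borel subgroup of $G'(k)$. By the Bruhat decomposition, a conjugation by $K_C$ achieves $\phi(-\la)=o$ for some $\la\in W\mu$. Then $\phi=g\sigma p^\la$ with $g\in K$, and $\xi=\phi(t\xi)=g\sigma(t\xi+\la)$. Thus $\xi=\xi_t(\la)$ by Lemma \ref{xi} (a), and $\phi\in Q_t(\la)f_\la$ by \eqref{coset}.

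Suppose that $g\in K$ conjugates $\phi\in Q_t(\la)f_\la$ to $\phi'\in Q_t(\la')f_{\la'}$. By \eqref{coset} we have $u_t(\phi)=\xi_t(\la)$ and $u_t(\phi')=\xi_t(\la')$. These points of $C$ are $K$-conjugate, so they are equal and $g\in Q_t(\la)$. Moreover $g(-\la)=-\la'$. The image of $Q_t(\la)$ in $G'(k)$ is a parabolic subgroup whose Levi subgroup has root system $\Phi_0$. By the Bruhat decomposition, $\la'$ is conjugate to $\la$ under the Weyl group of $\Phi_0$. So $\la'=\la$ by Lemma \ref{xi} (b), and $g\in A_t$. This proves (a).

Let $t'$ be close enough to $t$. Then each affine root that is negative at $\xi_t(\la)$ is negative at $\xi_{t'}(\la)$. Hence $Q_{t'}(\la)\subseteq Q_t(\la)$ and $S_{t'}(\la)\subseteq S_t(\la)$ for all $\la$. By (a), all the latter inclusions are equalities. This proves (b).

By \eqref{series}, we have $|\alpha(t\xi_t)|\le\frac t{1-t}$ for $\alpha\in\Phi$. So if $t\le\frac m{m+1}$, then $K_m$ fixes $t\xi_t$ and $-\la$. By \eqref{coset} we get $Q_tfK_m=Q_tf$. As $K_m$ is normal in $K$, the first part of (c) follows. For $t\le\frac12$, the $S_t(\la)$ are thus $|W\mu|$ disjoint, non-empty unions of Ekedahl--Oort classes. So each is a single class.
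\end{proof}

\subsection{The last interval.}\label{last}
From now on $t$ is larger than all non-regular values, and $\eps:=1-t$. Thus $w=w_\la$, and $f$ and $S(\la):=S_t(\la)$ do not depend on $t$. We say that the elements of $S(\la)$ have {\it type} $\la$. Section 3 will show that this agrees with the terminology of Section 1.

\begin{lem}\label{asym}
Let $\nu=\nu(\la)$. We have $\sigma\nu=w\nu=\nu$ and $\xi_t=\eps^{-1}\nu+\eta_t$, where $\eta_t$ is a rational function of $t$ without a pole at $1$. The point $\eta:=\eta_1$ satisfies $f(\eta)=\eta+\nu$. Moreover, $\delta(\la)=\rho(\mu+\la-2\nu)$.
\end{lem}

\begin{proof}
Let $\nu$ denote for the moment the average of the $\theta$-orbit of $\la$. Then $\la-\nu$ lies in the image of $1-\theta$, on which $1-\theta$ is invertible. So $\xi_t=(1-t\theta)^{-1}\theta\la$ has the stated form, with $\eta_t=(1-t\theta)^{-1}\theta(\la-\nu)$. At $t=1$ we get $f(\eta)=\eta+\nu$. As all $\xi_t$ are dominant, $\nu$ is dominant and $\eta$ is dominant for the root system $\Phi_\nu:=\{\alpha\mid\alpha(\nu)=0\}$. The dominant vectors $\sigma\nu$ and $\nu=w\sigma\nu$ are equal. Thus $w$ lies in the Weyl group of $\Phi_\nu$.

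From $\la-\nu=\theta^{-1}\eta-\eta$ we get $\la^\diamond-\nu=(w^{-1}\eta-\eta)^\diamond$. This is a non-positive combination of positive coroots of $\Phi_\nu$. So it is orthogonal to $\nu$ and it has a non-positive inner product with each point of $C$. Therefore $\nu$ is the point $\nu(\la)$ of $C$ nearest to $\la^\diamond$.

Among the positive roots, $\rho(\mu+\la)$ take the value $1$ at $\la$. This number exceeds $\delta(\la)$ by $\sum_{\alpha(\nu)>0}\alpha(\la)$. The sum of the roots with $\alpha(\nu)>0$ is $\theta$-invariant, so the excess is $2\rho(\nu)$.
\end{proof}

Let $M$ be the centralizer of $\nu$ in $G$. Let $N$ be generated by the $x_\alpha$ with $\alpha(\nu)>0$, and let $P:=MN$. The element $f$ lies in $M(L)\sigma$ and it normalizes $M(L)$ and $N(L)$. By Lemma \ref{asym} there exists $t_0<1$ such that, for every affine root $a$ of $M$, the sign of $a(\xi_t)$ is constant for $t_0<t<1$. For these $t$ the groups
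$$\cQ:=Q_t\cap P(L)\qquad\text{and}\qquad\cA:=A_t\cap P(L)$$
do not depend on $t$.

\begin{prop}\label{newton}
Each $\phi\in\cD$ of type $\la$ has Newton point $\nu(\la)$ and is $K$-conjugate to an element of $\cQ f$. If $g\in K$ conjugates some element of $\cQ f$ into $\cQ f$, then $g\in\cA$.
\end{prop}

\begin{proof}
Let $\nu'\in C$ be the Newton point of $\phi$, and let $P'=M'N'$ be attached to it as above. By [Ko1, 4.3 and 6.2], $\phi$ is $G(L)$-conjugate to an element $\phi_0\in M'(L)\sigma$ with $\phi_0^l=p^{l\nu'}\sigma^l$ for some $l\ge1$. We have $G(L)=KP'(L)$. So after a $K$-conjugation we can write $\phi=n\phi_1$, where $n\in N'(L)$ and $\phi_1$ is $M'(L)$-conjugate to $\phi_0$.

The building $\cB':=M'(L)V$ of $M'$ is a closed, convex subset of $\cB$. The group $\R\nu'$ acts on it by translations that commute with $M'(L)$ and $\sigma$. The isometry $z\mapsto\phi_0(z)-\nu'$ of $\cB'$ has a finite orbit, that of $o$. Hence it has a fixed point. So there exists $z\in\cB'$ with $\phi_1(z)=z+\nu'$. After a conjugation by $K\cap M'(O)$, we can assume that $z\in V$.

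Put $z_t:=z+\eps^{-1}\nu'$. Then
$$\dist(\phi_1(tz_t),z_t)=\dist(tz_t,z_t-\nu')=\eps|z|.$$
The contraction that defines $u_t(\phi_1)$ has ratio $t$ and it preserves $\cB'$. Thus $u_t(\phi_1)$ lies in $\cB'$, within distance $|z|$ of $z_t$. We can therefore write
$$u_t(\phi_1)=m_t(\xi),\qquad \xi=v_t+\eps^{-1}\nu',$$
where $m_t\in K\cap M'(O)$, and where $v_t\in V$ is dominant for $M'$ and $|v_t|\le2|z|$.

Let $t$ be close to $1$. Then $\xi\in C$, and $\xi$ is fixed by the bounded subset $\{m^{-1}nm\mid m\in M'(O)\}$ of $N'(L)$. So $n$ fixes $u_t(\phi_1)$, and therefore $u_t(\phi)=u_t(\phi_1)$. Thus $m_t^{-1}\phi m_t\in P'(L)\sigma$ has the fixed point $\xi\in C$. The proof of Theorem \ref{partition} (a) shows that $\xi=\xi_t(\la)$ and that a conjugation by $K_C\subseteq P'(O)$ takes this element into $Q_tf$. If we multiply the equality $\xi=\xi_t(\la)$ by $\eps$ and let $t$ tend to $1$, we get $\nu'=\nu(\la)$. So $P'=P$, and $\phi$ is conjugate to an element of $Q_tf\cap P(L)\sigma=\cQ f$.

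Let $g$ be as in the last assertion. By Theorem \ref{partition} (a), we have $g\in A_t$ for all $t>t_0$. If $\alpha(\nu)<0$, then $\alpha(\xi_t)$ tends to $-\infty$. So for each $m$ we have $Q_t\subseteq K_mP(O)$ when $t$ is close to $1$. Hence $g\in P(O)$ and $g\in\cA$.
\end{proof}

\section{Proof of Theorem \ref{normal}}

We fix $\la$ and keep the notations of Subsection \ref{last}. We write $I$ and $I'$ for $I_\la$ and $I'_\la$. The group $\cA$ acts on $\cQ$ by
$$h*g:=h\,g\,({}^fh)^{-1}.$$
By Proposition \ref{newton}, the map $g\mapsto gf$ identifies the orbits of this action with the $K$-conjugacy classes of type $\la$.

We have $\cQ=\cQ_M\ltimes N(O)$ and $\cA=\cA_M\ltimes\cA_N$, where an index denotes the intersection with $M(L)$ or $N(L)$. For $s\in k^I$ and $s'\in k^{I'}$ we have $\phi_\la(s,s')=x(s)x'(s')f$, where
$$x(s):=\prod_{\alpha\in I}x_\alpha([s_\alpha])\in\cQ_M,\qquad x'(s'):=\prod_{\alpha\in I'}\dot w\sigma\,x_\alpha([s'_\alpha])\,(\dot w\sigma)^{-1}\in N(O).$$
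Thus $\phi_\la(s,s')$ has type $\la$ and Newton point $\nu(\la)$. It remains to show that each $\cA$-orbit contains $x(s)x'(s')$ for a finite, non-empty set of pairs $(s,s')$.

\subsection{A filtration of $\cQ_M$.}
We have $\cQ_M=U(R)$, where $R$ is the set of affine roots $a$ of $M$ with $a(o)\ge0$ and $a(\xi_t)\ge0$ for $t>t_0$. As $\la$ is minuscule and $\Phi_0$ vanishes at $\la$, the elements of $R$ that are negative at $-\la$ are exactly those of $I$. So $\cA_M=U(R\setminus I)$.

Let $a\in R$ lie outside $\Phi_0\cup\{0\}$. By Lemmas \ref{xi} and \ref{asym}, $a(\xi_t)$ is a non-zero power series in $\eps$. Its leading term is $\gamma\eps^j$ with $\gamma>0$ and $j\ge0$, and we call this term the {\it depth} of $a$. We order depths by their size for small $\eps$. Only finitely many $a\in R$ have $a(\eta)$ below a given bound. So the depths form a sequence $r_1<r_2<\cdots$, and each is attained finitely many times. Let $\cQ_i$ be generated by the $U_a$ with $a\in R$ of depth at least $r_i$, and let $\cA_i:=\cA\cap\cQ_i$.

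The depth of a sum is at least the depth of each term, and it is larger if the two terms have the same depth. So the commutator relations show that $\cQ_i$ is normal in $\cQ_M$, that
$$\cQ_i/\cQ_{i+1}=\bigoplus_{a\in R\text{ of depth }r_i}U_a/U_{a+1},$$
and that $\cQ_M$ acts $k$-linearly on this vector space. We have $\cQ_i/\cQ_{i+1}=\cA_i/\cA_{i+1}\oplus Y_i$, where $Y_i$ is the sum of the terms with $a\in I$. The group $\cQ_M/\cQ_1=\cA_M/\cA_1$ is connected and reductive with root system $\Phi_0$, and $f$ induces a Frobenius endomorphism on it.

Let $a\in R\setminus I$. Then $(fa)(o)=a(-\la)\ge0$ and
\begin{equation}\label{key}
(fa)(\xi_t)=a(t\xi_t)=t\,a(\xi_t)+\eps\,a(o)\ge t\,a(\xi_t).
\end{equation}
Thus $fa\in R$, and $f$ does not lower the depth of $a$. We conclude that ${}^f\!\cA_i\subseteq\cQ_i$. The induced map $\cA_i/\cA_{i+1}\to\cQ_i/\cQ_{i+1}$ is $\sigma$-linear.

\begin{lem}\label{Mpart}
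Let $g\in\cQ_M$. For $i\ge1$, let $\Sigma_i$ be the set of pairs $(h,s)\in\cA_M/\cA_i\times k^I$ such that $h*g\equiv x(s)$ modulo $\cQ_i$ and such that $s_\alpha=0$ whenever $\alpha$ has depth at least $r_i$. Then each $\Sigma_i$ is finite. Moreover, there exists $(h,s)\in\cA_M\times k^I$ with $h*g=x(s)$.
\end{lem}

\begin{proof}
By Lang's theorem, $\Sigma_1$ is finite and non-empty. We check that the fibres of $\Sigma_{i+1}\to\Sigma_i$ are finite and non-empty. Let $(h,s)$ represent an element of $\Sigma_i$. Write $g_1:=h*g=v\,x(s)$ with $v\in\cQ_i$. An element of the fibre has the form $(h_1h,s+s_1)$ with $h_1\in\cA_i/\cA_{i+1}$ and $s_1\in Y_i$. The condition on $(h_1,s_1)$ is the equation
$$h_1-\tau(h_1)+v=s_1\quad\text{in }\cQ_i/\cQ_{i+1},$$
where $\tau(h_1):=g_1\,{}^fh_1\,g_1^{-1}$ is $\sigma$-linear. Let $\pi$ be the projection onto $\cA_i/\cA_{i+1}$ along $Y_i$. The equation says that $(1-\pi\tau)(h_1)=-\pi(v)$, and then it determines $s_1$. As $\pi\tau$ is a $\sigma$-linear endomorphism of a finite dimensional $k$-vector space, $1-\pi\tau$ is surjective with finite kernel. This proves our assertion on the fibres.

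The groups $\cQ_i$ tend $p$-adically to $1$. So a compatible sequence of elements of the $\Sigma_i$ converges to a pair $(h,s)$ with $h*g=x(s)$.
\end{proof}

\subsection{A filtration of $N(O)$.}
Choose $y\in\eta+\R\nu$ such that $\alpha(y)>0$ whenever $\alpha(\nu)>0$. For $r>0$, let $N_r$ be generated by the $U_a\subseteq N(O)$ with $a(y)\ge r$. Here and below, $r+$ stands for a number slightly larger than $r$. For small $r$ we have $N_r=N(O)$, and $N_r/N_{r+}$ is central in $N(O)/N_{r+}$. The group $\cQ_M$ fixes $y$, so it normalizes each $N_r$.

\begin{lem}\label{Npart}
Let $m\in\cQ_M$ and $n\in N(O)$. There exists a unique pair $(h,s')\in\cA_N\times k^{I'}$ with $h*(mn)=m\,x'(s')$. If $r>\alpha(y)$ for all $\alpha\in\Phi$, then $s'$ depends only on $m$ and on the class of $n$ modulo $N_r$.
\end{lem}

\begin{proof}
The group ${}^f\!\cA_N$ is generated by the $U_a\subseteq N(O)$ with $a(\theta\la)\ge0$. The affine roots of $N(O)$ that are missing from it are the $\theta\alpha$ with $\alpha\in I'$. When $s'_\alpha$ runs through $k$, the corresponding factor of $x'(s')$ runs through representatives of $U_{\theta\alpha}/U_{\theta\alpha+1}$. So $N_r/N_{r+}$ is the direct sum of the image of ${}^f\!\cA_N\cap N_r$ and of the space $Y'_r$ given by the factors with $(\theta\alpha)(y)=r$.

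We take $g:={}^fh$ as the unknown. The equation is $\psi(g)\,n\,g^{-1}=x'(s')$, where $\psi(g):=m^{-1}f^{-1}gfm$. For an affine root $a$ of $N$ we have $(f^{-1}a)(y)=a(y+\nu)>a(y)$. Thus $\psi$ maps ${}^f\!\cA_N\cap N_r$ into $N_{r+}$. As in the proof of Lemma \ref{Mpart}, lifting a solution modulo $N_r$ to a solution modulo $N_{r+}$ amounts to solving an equation in $N_r/N_{r+}$. It now reads $v-g_1=s_1$, with $v$ given, with $g_1$ in the image of ${}^f\!\cA_N\cap N_r$, and with $s_1\in Y'_r$. It has exactly one solution. Both assertions follow by induction on the jumps $r$.
\end{proof}

\subsection{End of the proofs.}
Let $g=g_Mg_N\in\cQ$, with $g_M\in\cQ_M$ and $g_N\in N(O)$. Lemma \ref{Mpart} followed by Lemma \ref{Npart} shows that the orbit of $g$ contains some $x(s)x'(s')$.

To prove finiteness, choose $r$ as in Lemma \ref{Npart}. Choose $i$ so large that all elements of $I$ have depth less than $r_i$ and that $\cQ_i$ acts trivially on $N(O)/N_r$. Suppose that $(h_Nh_M)*g=x(s)x'(s')$, with $h_N\in\cA_N$ and $h_M\in\cA_M$. Then $(h_M\cA_i,s)$ lies in the finite set $\Sigma_i$ attached to $g_M$. We have $h_M*g=x(s)n$, with $n:={}^fh_M\,g_N\,({}^fh_M)^{-1}$. The class of $n$ modulo $N_r$ depends only on $h_M\cA_i$. By Lemma \ref{Npart}, $s'$ is thus determined by our element of $\Sigma_i$. So there are at most $|\Sigma_i|$ pairs $(s,s')$. This proves Theorem \ref{normal}.

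Let $G=\mathbf{GL}_{c+d}$. The proof of Lemma \ref{asym} shows that the concave polygon with slopes $\nu(\la)$ lies on or above the path of $\la$, and that its end points and break points lie on this path. So it is the polygon of Section 1, and Theorem \ref{GL} follows. \qed

\begin{exa}
Let $c=d=2$. The supersingular words are $0011$ and $0101$. The first gives the superspecial group. For the second we have $(1-t^4)\xi_t=(1+t,\,1+t^3,\,t+t^2,\,t^2+t^3)$, and the normal form is
$$e_1\mapsto e_3,\qquad e_3\mapsto e_4,\qquad e_4\mapsto pe_2+p[s]e_3,\qquad e_2\mapsto pe_1 .$$
For $s=0$ this is the group $C_2$ of [NV, Example 3.3].
\end{exa}

\begin{exa}
The dependence on $t$ is already visible for $c=3$, $d=2$, and $\la=00101$. For $t\le\frac12$ we have $w=(1\,3)(2\,4\,5)$, so $f$ has slopes $\frac12$ and $\frac13$. For $t^2+t^3>1$ we have
$$(1-t^5)\xi_t=(1+t,\ t+t^2,\ 1+t^4,\ t^2+t^3,\ t^3+t^4)$$
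and $w=(1\,2\,4\,5\,3)$. Now $f$ has the single slope $\frac25$, which is the slope of the concave hull of $\la$.
\end{exa}

\section{Proof of Theorem \ref{geometry}}

\subsection{A choice of $t$.}\label{choice}
We fix $\la$ and keep the notations of Subsection \ref{last}. Until Subsection \ref{endgeo}, both choices of $G'$ are allowed. We choose $t>t_0$ such that $\xi:=\xi_t$ and $y:=\eta+\eps^{-1}\nu$ have the following two properties:

\medskip
(i) we have $\alpha(y-\nu)>0$ whenever $\alpha(\nu)>0$;

\smallskip
(ii) each affine root of $N$ has non-zero values of the same sign at $\xi$ and at $y$.

\medskip\noindent
This is possible. Indeed, as $\nu$ is rational, the zeros of the affine roots of $N$ on the line $\eta+\R\nu$ form a discrete, periodic set. So we can let $t$ tend to $1$ in such a way that $y$ stays away from this set, while $\xi-y$ tends to $0$.

For $v\in V$ and $r\ge0$, let $\cP_{v,r}$ be generated by the $U_a$, where $a$ runs through the affine roots of $P$ with $a(v)\ge r$. These are the Moy--Prasad subgroups of $\cP_v:=\cP_{v,0}$. They are normal in $\cP_v$, and for $r>0$ the quotient $\cP_{v,r}/\cP_{v,r+}$ is a vector space on which $\cP_v$ acts linearly. From (i), (ii), and the choice of $t_0$ we get
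$$\cP_{y,0+}\subseteq\cP_\xi\subseteq\cP_y,\qquad\cQ\subseteq\cP_{y-\nu},\qquad f^{-1}\cP_{y,r}f=\cP_{y-\nu,r}\subseteq\cP_{y,r}.$$
The quotient $\mathsf G:=\cP_y/\cP_{y,0+}$ is a connected, reductive group. Its roots are the non-constant affine roots of $M$ that vanish at $\eta$. The group $\cP_{y-\nu}$ surjects onto $\mathsf G$, and $f$ induces a Frobenius endomorphism $F$ of $\mathsf G$. The image $\mathsf P$ of $\cP_\xi$ in $\mathsf G$ is a parabolic subgroup. It has an $F$-stable Levi subgroup with root system $\Phi_0$. The formula for $h*g$ defines an action of $\cP_{y-\nu}$ on $\cP_y$.

\begin{lem}\label{lang}
{\bf (a)} For $g\in\cP_y$ and $r\ge0$, the coset $\cP_{y,r}\,g$ is a single orbit of $\cP_{y-\nu,r}$.

\smallskip\noindent
{\bf (b)} The group $\cP_{y-\nu}/\cP_{y-\nu,r}$ acts on $\cP_y/\cP_{y,r}$ transitively and with finite stabilizers.

\smallskip\noindent
{\bf (c)} Let $r$ be so large that $\cP_{y,r}\subseteq\cA\cap K_1$. Put $\bar\cA:=\cA/\cP_{y-\nu,r}$ and $\bar\cQ:=\cQ/\cP_{y,r}$. The $K$-conjugacy classes of type $\la$ correspond bijectively to the $\bar\cA$-orbits in $\bar\cQ$, and $\dim\bar\cQ-\dim\bar\cA=\delta(\la)$.
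\end{lem}

\begin{proof}
The endomorphism $\psi(h):=(gf)^{-1}h(gf)$ of $\cP_y$ maps $\cP_{y,r}$ onto $\cP_{y-\nu,r}$, and $\psi(h)*g=\psi(h)h^{-1}g$. On each graded piece of the filtration, the map $h\mapsto\psi(h)h^{-1}$ is surjective. On $\mathsf G$ this is Lang's theorem, and on the other pieces it holds because $\psi$ is $\sigma^{-1}$-linear. By successive approximation, this map is surjective on $\cP_{y,r}$. So (a) holds.

By (a), the action in (b) is transitive, and the stabilizer of the class of $g$ is the image of the centralizer of $gf$ in $\cP_{y-\nu}$. The centralizer of $gf$ in $G(L)$ is the group of points of an algebraic group over $\mathbb Q_p$. So its intersection with $\cP_{y-\nu}$ is $p$-adically compact. As $\cP_{y-\nu,r}$ is open in $\cP_{y-\nu}$, (b) follows.

The first part of (c) follows from (a) and Proposition \ref{newton}. By Theorem \ref{normal} and (b), the morphism $\bar\cA\times\mathbb A^{\delta(\la)}\to\bar\cQ$ that takes $(h,s,s')$ to $h*(x(s)x'(s'))$ is surjective with finite fibres. This gives the dimension.
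\end{proof}

\subsection{The tower.}
For $r>0$ put
$$\cQ^r:=\cQ\,\cP_{\xi,r}\qquad\text{and}\qquad\cA^r:=\cQ^r\cap f^{-1}\cQ^rf\subseteq\cP_{y-\nu}.$$
Let $\cL(g):=g^{-1}\,{}^fg$, and put
$$\tilde Z^r:=\{g\in\cP_{y-\nu}\mid\cL(g)\in\cQ^r\},\qquad Z^r:=\tilde Z^r/\cA^r .$$
Thus $Z^r$ is a closed subvariety of the finite dimensional homogeneous space $\cP_{y-\nu}/\cA^r$. These objects change at only finitely many values of $r$.

For large $r$ we have $\cQ^r=\cQ$ and $\cA^r=\cA$. We then write $\tilde Z_\la$ and $Z_\la$ for $\tilde Z^r$ and $Z^r$. As $\cL(g)=g^{-1}*1$, Lemma \ref{lang} (b) and (c) give $\dim Z_\la=\delta(\la)$.

The affine roots of $P$ that vanish at $\xi$ lie in $\Phi_0\cup\{0\}$, so they vanish at $o$. Hence for small $r$ we have $\cQ^r=\cP_\xi$. In this case $\cA^r$ is the inverse image of $\mathsf P\cap F^{-1}(\mathsf P)$ in $\cP_{y-\nu}$. With $\mathsf P_1:=F^{-1}(\mathsf P)$, we get
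\begin{align*}
Z^r&=\{g\in\mathsf G\mid g^{-1}F(g)\in F(\mathsf P_1)\}/(\mathsf P_1\cap F(\mathsf P_1))\\
&\cong\{g\mathsf P_1\in\mathsf G/\mathsf P_1\mid g^{-1}F(g)\in\mathsf P_1F(\mathsf P_1)\}.
\end{align*}
This is the classical Deligne--Lusztig variety attached to $\mathsf P_1$ and its $F$-stable Levi subgroup.

\begin{prop}\label{tower}
For each $r>0$, the morphism $Z^{r+}\to Z^r$ is an affine bundle.
\end{prop}

\begin{proof}
Let $D$ be the set of affine roots $a$ of $P$ with $a(\xi)=r$ and $a(o)<0$. The homogeneous space $E:=\cQ^r/\cQ^{r+}$ is the quotient $\bigoplus_{a\in D}U_a/U_{a+1}$ of $\cP_{\xi,r}/\cP_{\xi,r+}$. On it, $\cQ$ acts linearly, $\cP_{\xi,r}$ acts by translations, and $\cP_{\xi,r+}$ acts trivially. So $\cQ^r$ acts on $E$ by affine transformations.

The group $\cA^r$ is generated by the $U_a$ that it contains, and each of them lies in $\cQ^{r+}$ or has $a\in D$. Hence $\cA^r=(\cA^r\cap\cP_{\xi,r})(\cA^r\cap\cQ^{r+})$. So the $\cA^r$-orbit of $0\in E$ is the linear subspace $E'$ spanned by the terms with $U_a\subseteq\cA^r$.

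Let $h\in\cA^r$ act on $E\times E$ through $(h,{}^fh)$. The stabilizer of $(0,0)$ is $\cA^{r+}$. We check that the orbit of $(0,0)$ is $E'\times E$. Let $a\in D$ and $b:=f^{-1}a$. As $\theta\la$ is minuscule, we have $b(o)=a(\theta\la)\le a(o)+1\le0$. As in \eqref{key}, we have
$$r=a(\xi)=b(t\xi)=t\,b(\xi)+\eps\,b(o)\le t\,b(\xi).$$
So $b(\xi)>r$. Thus $U_b\subseteq\cP_{\xi,r+}$ and ${}^fU_b=U_a\subseteq\cP_{\xi,r}$. It follows that $U_b$ lies in $\cA^r$, that it acts trivially on the first factor, and that it acts on the second factor by all translations in the direction $a$. As $a\in D$ is arbitrary, the orbit is $E'\times E$.

We conclude that $\tilde Z^r/\cA^{r+}=\tilde Z^r\times^{\cA^r}(E'\times E)$. For $g\in\tilde Z^r$ and $h\in\cA^r$, the element $\cL(gh)=h^{-1}\cL(g)\,{}^fh$ lies in $\cQ^{r+}$ if and only if $\cL(g)({}^fh\cdot0)=h\cdot0$. So $Z^{r+}$ is the locus of the triples $(g,v',v)$ with $v=\cL(g)^{-1}v'$. This is a graph, and therefore
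$$Z^{r+}\cong\tilde Z^r\times^{\cA^r}E'.$$
The right hand side is the bundle over $Z^r$ associated to an action of $\cA^r$ on $E'$ by affine transformations. Torsors under the affine group of $E'$ are Zariski locally trivial, so it is an affine bundle.
\end{proof}

\subsection{End of the proof of Theorem \ref{geometry}.}\label{endgeo}
Let $G'=G$. By Theorem \ref{partition} and Proposition \ref{newton}, $X(\phi)$ is the disjoint union of the sets
$$X_\la:=\{gK\mid g^{-1}\phi g\in S(\la)\}$$
with $\nu(\la)=\nu$. Fix such a $\la$. The elements $\phi$ and $f$ of $\cD$ have the same Newton point and the same Kottwitz invariant. So they are $G(L)$-conjugate (see [Ko2, 4.13]), and we can assume that $\phi=f$. By Proposition \ref{newton}, the map $g\cA\mapsto gK$ is a bijection
$$\{g\in G(L)\mid\cL(g)\in\cQ\}/\cA\longrightarrow X_\la .$$
If $\cL(g)\in\cQ$, then Lemma \ref{lang} (a) with $r=0$ gives $h\in\cP_{y-\nu}$ with $\cL(h)=\cL(g)$. Thus $h\in\tilde Z_\la$ and $gh^{-1}\in J$. So the source of the bijection is $J\times^{J_\la}Z_\la$, where $J_\la:=J\cap\cP_{y-\nu}$.

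The group $J$ centralizes the Newton cocharacter $\nu$ of $f$, so it lies in $M(L)$. Hence $J_\la$ is the group of $f$-fixed points in the parahoric subgroup of $M(L)$ attached to $\eta$. It is thus a parahoric subgroup of $J$. It acts on all the $Z^r$ by left multiplication. The map $Z_\la\to X(\phi)$ is a morphism, being the restriction of the orbit map $\cP_{y-\nu}/\cA\to G(L)/K$. Theorem \ref{geometry} now follows from Proposition \ref{tower}. \qed

\subsection{Proof of Corollary \ref{count}.}
We choose the $x_\alpha$ and $\dot w$ over $\Z_p$. Then $f$ and all the groups above are stable under the $q$-Frobenius $\mathrm{Fr}$.

For (a), we use the correspondence of Lemma \ref{lang} (c), which commutes with $\mathrm{Fr}$. A class that contains an $\mathrm{Fr}$-fixed element gives an $\mathrm{Fr}$-stable orbit. Conversely, $\bar\cA$ is connected, so by Lang's theorem an $\mathrm{Fr}$-stable orbit contains a point $\bar g\in\bar\cQ(\F_q)$. This point lifts to an $\mathrm{Fr}$-fixed element of $\cQ$. So we have to count the stable orbits.

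Let $\Gamma$ be the stabilizer of $\bar g$; it is finite. The rational points of the orbit of $\bar g$ form the set $\{h\in\bar\cA\mid h^{-1}\mathrm{Fr}(h)\in\Gamma\}/\Gamma$. By Lang's theorem this set has $|\bar\cA(\F_q)|$ elements. Thus there are $|\bar\cQ(\F_q)|/|\bar\cA(\F_q)|$ stable orbits. The groups $\bar\cQ$ and $\bar\cA$ are extensions of the same reductive group by connected, unipotent groups. So this ratio is $q^{\dim\bar\cQ-\dim\bar\cA}=q^{\delta(\la)}$.

For (b), let $Q(q)$ and $A(q)$ be the intersections of $Q_t$ and $A_t$ with $K(q)$. Let $\phi\in K(q)\sigma p^\mu K(q)$ have type $\la$. By Theorem \ref{partition} (a), the elements $g\in K$ with $g^{-1}\phi g\in Q_tf$ form one coset of $A_t$. This coset is $\mathrm{Fr}$-stable. For large $m$, the group $A_t$ contains $K_m$ and $A_t/K_m$ is connected. So the coset meets $K(q)$, by Lang's theorem. Hence the elements of type $\la$ form a disjoint union of $[K(q):A(q)]$ conjugates of $Q(q)f$. Their measure is $[Q(q):A(q)]$ times the measure of the coset $K(q)f$, and the latter does not depend on $\la$. Finally, $Q_t/A_t$ is an affine space with one coordinate for each positive root $\alpha$ with $\alpha(\la)=1$. So $[Q(q):A(q)]=q^{\rho(\mu+\la)}$. \qed

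\begin{exa}
Up to isomorphism over $\overline\F_p$, there are $1+q+2q^2+q^3$ supersingular $p$-divisible groups of height $6$ that have a model over $\F_q$. For principally quasi-polarized supersingular groups of height $2d$, the types are the $\binom{d}{\lfloor d/2\rfloor}$ symmetric Dyck words. For $d=2$, $3$, and $4$, the corresponding numbers are $1+q$, $1+q+q^2$, and $1+q+q^2+2q^3+q^4$.
\end{exa}

\end{document}
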